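\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Algebraic Independence of Hecke-Mahler Series\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\beta$ be a Pisot or Salem number. For a totally real field $K\neq\Q$, form the sum of $\beta^{-\Tr x}$ over the totally positive integers $x$ of $K$. We show that these sums, one for each isomorphism class of fields, are algebraically independent. We also obtain algebraic independence for Hecke-Mahler series with several algebraic slopes or several summation variables, and transcendence for values of Ehrhart series of irrational polytopes. All of this follows from one theorem on sums over the lattice points of polyhedra with algebraic normals.
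\end{abstract}

\section{Introduction}

This paper establishes algebraic independence for higher-dimensional analogues of the Hecke-Mahler series $\sum_{n\geq0}\lfloor n\theta+\alpha\rfloor\beta^{-n}$. The base $\beta$ is any Pisot or Salem number, for instance any integer $\beta\geq2$. The principal example is Hecke's series
\begin{equation}\label{eq:hecke}
\sum_{x\in\mathcal O_K,\;x\succ0}\beta^{-\Tr x},
\end{equation}
where $K\neq\Q$ is a totally real number field and $x\succ0$ means that $x$ is totally positive. We show that the numbers~\eqref{eq:hecke} attached to pairwise non-isomorphic fields are algebraically independent. We also find all algebraic relations when $\mathcal O_K$ is replaced by other lattices and quasi-polynomial weights are inserted (Theorem~\ref{thm:hecke}). Two further examples are
\begin{equation}\label{eq:multi}
\sum_{n=0}^\infty f\bigl(\lfloor n\theta_1+\alpha_1\rfloor,\ldots,\lfloor n\theta_r+\alpha_r\rfloor\bigr)\beta^{-n}
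\quad\text{and}\quad
\sum_{n_1,\ldots,n_r\geq0}\frac{f\bigl(\lfloor n_1\theta_1+\cdots+n_r\theta_r+\alpha\rfloor\bigr)}{\beta^{n_1+\cdots+n_r}}.
\end{equation}
Here $1,\theta_1,\ldots,\theta_r$ are real algebraic numbers, linearly independent over $\Q$, and the intercepts are arbitrary real numbers. In each family the values given by the non-constant monomials $f$ are algebraically independent (Theorem~\ref{thm:slopes}). Theorem~\ref{thm:ehrhart} treats Ehrhart series of polytopes with algebraic vertices.

The classical series, introduced by Hecke~\cite{Hecke}, is a sum over the lattice points of a plane sector. Its transcendence was proved, in increasing generality, by Mahler~\cite{Mahler}, Loxton and van der Poorten~\cite{LP}, Bugeaud and Laurent~\cite{BL}, and Luca, Ouaknine and Worrell~\cite{LOW1}. The last three authors~\cite{LOW2} then proved transcendence of~\eqref{eq:multi} for $r=1$, for every irrational slope and every algebraic base. For quadratic slopes, Mahler's method gives algebraic independence; see Nishioka~\cite{Nishioka}, Masser~\cite{Masser}, Pellarin~\cite{Pellarin}, and Adamczewski and Faverjon~\cite{AF}. Pellarin~\cite[Problems 1 and 2]{Pellarin} asked for the corresponding results for Hecke's series and for totally real fields of degree greater than two. The coefficients of~\eqref{eq:hecke} in higher degree were studied by Ash and Friedberg~\cite{AshF}. As far as we know, even transcendence was open for~\eqref{eq:hecke} in degree at least three, and for~\eqref{eq:multi} with $r\geq2$ and general $f$. Theorem~\ref{thm:hecke} answers Pellarin's questions for Hecke's series in every degree, at points whose coordinates are powers of $\beta$ times roots of unity. We do not treat other algebraic points, or transcendental slopes, so our results do not contain the theorem of~\cite{LOW2}.

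Our starting point is the idea of~\cite{LOW2} that the coefficients nearly satisfy a linear recurrence built from iterated differences. That paper, like the later criteria of Nguyen~\cite{Nguyen} and of Seo and Steiner~\cite{SS}, needs the recurrence to fail on a bounded number of blocks, each of which becomes a variable in the Subspace Theorem. The recurrences that we can construct in higher dimension may fail at as many as $X^{\varepsilon}$ of the first $X$ positions, so we proceed differently. A polynomial in our series is itself a sum over product polyhedra. We apply a recurrence to this sum and confine the failures to boundedly many thin boxes. The Subspace Theorem then shows that two such boxes can cancel only if a rational linear map identifies faces of the polyhedra. The aim of isolating a non-zero block between long runs of zeros comes from Bailey, Borwein, Crandall and Pomerance~\cite{BBCP} and Kaneko~\cite{Kaneko}, who exclude cancellation by positivity. Our recurrences are in the spirit of Barvinok's short rational generating functions~\cite{Barvinok}.

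\section{Preliminaries}

We write $\N=\{0,1,\ldots\}$. A \emph{lattice} is a free abelian group $\Lambda$ of finite rank with a chosen basis, so that $V=\Lambda\otimes\R$ has coordinates and a Euclidean norm $\|\cdot\|$. Subspaces and linear maps are called \emph{rational} or \emph{algebraic} if they are defined over $\Q$ or over $\overline\Q\cap\R$. For a rational subspace $W$ we denote by $W^*$ the space of \emph{algebraic} linear forms on $W$. It is a vector space over $\overline\Q\cap\R$. Asymptotic notation refers to a parameter tending to infinity, usually $X$, and implied constants do not depend on that parameter.

We use Minkowski's theorems on successive minima and the following consequence of them~\cite{Cassels}. For any norm $|\cdot|$ on $V$, the lattice has a \emph{reduced basis} $(b_j)$, meaning that $|\sum c_jb_j|\gg\max_j|c_j||b_j|$ with a constant depending only on the rank. The one deep result that we need is Schmidt's Subspace Theorem~\cite[Chapter VI]{Schmidt}.

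\begin{theorem}\label{thm:subspace}
Let $m\geq2$, let $\phi_1,\ldots,\phi_m$ be linearly independent linear forms in $m$ variables with algebraic coefficients, and let $\delta>0$. The non-zero $y\in\Z^m$ with $|\phi_1(y)\cdots\phi_m(y)|<\|y\|^{-\delta}$ lie in finitely many proper rational subspaces.
\end{theorem}

Throughout, $\beta$ is a Pisot or Salem number: a real algebraic integer $\beta>1$ whose other conjugates have modulus at most $1$. This hypothesis enters only through the following standard gap principle.

\begin{proposition}\label{prop:gap}
Let $e_n$ be integers with $e_n=0$ for $n<0$, with $|e_n|\leq C(n+1)^C$ for $n\geq0$, and with $\sum e_n\beta^{-n}=0$. Let $X$ be large in terms of $C$ and $\beta$. If $m\leq X$ is an integer and $e_n=0$ for $m<n\leq m+\log^2X$, then $\sum_{n\leq m}e_n\beta^{-n}=0$.
\end{proposition}
\begin{proof}
The algebraic integer $\sum_{n\leq m}e_n\beta^{m-n}=-\sum_{n>m}e_n\beta^{m-n}$ has modulus $\ll X^C\beta^{-\log^2X}$. Its images under the other embeddings of $\Q(\beta)$ are $\ll X^{C+1}$. Hence its norm is zero.
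\end{proof}

We apply the Subspace Theorem in the following form. The notion of degree is modelled on that of Faltings and W\"ustholz~\cite{FW}.

\begin{proposition}\label{prop:degree}
Let $X\to\infty$ along a sequence, and let $S_X\subseteq\Lambda$ be non-empty sets of vectors of norm at most $X^3$. After passing to a subsequence, there is a rational subspace $W$ containing every $S_X$ such that
\[
h(\phi):=\lim\frac{\log\max_{s\in S_X}|\phi(s)|}{\log X}\in[-\infty,3]
\]
exists for all $\phi\in W^*$ and the following holds. For a rational subspace $Y\subseteq W^*$, let $\deg Y$ be the least value of $\sum h(\phi_j)$ over the bases $(\phi_j)$ of $Y$. Then $\deg Y\geq0$, and the rational subspaces of degree zero are closed under sums and intersections.
\end{proposition}
\begin{proof}
Choose $W$ of least dimension containing $S_X$ for infinitely many $X$, and keep only those $X$. As $W^*$ is countable, we can make all the limits exist. The sets $\mathcal F_s=\{\phi:h(\phi)\leq s\}$ are subspaces, so $h$ takes finitely many values.

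Suppose that $Y$ has a basis $\phi_1,\ldots,\phi_m$ with $\sum h(\phi_j)<0$. Let $\overline W$ be the quotient of $W$ by the common kernel of $Y$. If $m=1$, the image of $S_X$ in $\overline W$ is eventually $\{0\}$, against the choice of $W$. If $m\geq2$, take $s_0,\ldots,s_{m-1}$ in this image and having the same span as it, and put $y_c=\sum_jc^js_j$. There is $\delta>0$ such that, for each fixed integer $c$ and all large $X$, the vector $y_c$ is zero or satisfies the inequality of Theorem~\ref{thm:subspace}. It therefore lies in one of $r$ fixed proper subspaces. Among $y_0,\ldots,y_{rm}$ some $m$ lie in the same subspace. By the Vandermonde determinant, so does the image of $S_X$. This again contradicts the choice of $W$.

Thus all degrees are non-negative, and $h$ is finite on non-zero forms. Taking a basis adapted to the filtration gives
\[
\deg Y=3\dim Y-\int_{-\infty}^3\dim(Y\cap\mathcal F_s)\,ds.
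\]
Since $(Y+Z)\cap\mathcal F_s\supseteq(Y\cap\mathcal F_s)+(Z\cap\mathcal F_s)$, we get $\deg(Y+Z)+\deg(Y\cap Z)\leq\deg Y+\deg Z$. The last assertion follows.
\end{proof}

Let $d=\dim V$. An algebraic subspace $U$ of dimension $u$, with $0<u<d$, is \emph{stable} if
\[
\dim(U\cap W)<\frac ud\dim W\qquad\text{for every rational subspace }W\neq0,V.
\]
This is a strict form of the condition characterising Schmidt's Roth systems~\cite{Schmidt}. A line is stable if it lies in no rational hyperplane. A hyperplane is stable if it contains no non-zero rational vector. For stable $U$ we put $\kappa=u/(d-u)$ and
\[
B(N):=\{\xi+\zeta:\ \xi\in U,\ \zeta\in U^\perp,\ \|\xi\|\leq N,\ \|\zeta\|\leq N^{-\kappa}\}.
\]
The volume of $B(N)$ does not depend on $N$.

\begin{proposition}\label{prop:stable}
Let $U$ be stable and let $\ell$ be a non-zero rational linear form on $V$.
\begin{enumerate}
\item[(i)] The identity is the only rational automorphism of $V$ that preserves $U$ and $\ell$.
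\item[(ii)] If $Y\neq0,V^*$ is a rational subspace of $V^*$, then the forms in $Y$ vanishing on $U$ make up a space of dimension less than $\frac{d-u}{d}\dim Y$.
\item[(iii)] As $N\to\infty$, all successive minima of $B(N)$ with respect to $\Lambda$ are $N^{o(1)}$.
\item[(iv)] If $x\in\Lambda\cap N^{o(1)}B(N)$ is non-zero, then $|\ell(x)|=N^{1+o(1)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $A$ be such an automorphism and put $C=A-I$. Then $CU\subseteq U$, and $C$ is singular because $\ell C=0$. If $C\neq0$, stability gives $u\leq\dim(U\cap\ker C)+\dim(U\cap\im C)<u$.

(ii) Let $W$ be the common kernel of $Y$ and $w=\dim W$. The dimension in question is $d-w-u+\dim(U\cap W)<(d-w)(d-u)/d$.

(iii), (iv) Let $0\neq x\in\Lambda\cap\rho B(N)$ with $\rho\leq N^{o(1)}$. Along any sequence of values of $N$, apply Proposition~\ref{prop:degree} to the sets $\{x\}$, with $X=N$. Every form in $W^*$ has $h\leq1$. A form vanishing on $U\cap W$ extends to one vanishing on $U$, and so has $h\leq-\kappa$. Therefore
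\[
0\leq\deg W^*\leq(1+\kappa)\dim(U\cap W)-\kappa\dim W.
\]
The right side is negative unless $W=V$, when it is zero. So $W=V$ and neither bound on $h$ can be improved: $h(\phi)=1$ for every $\phi$ not vanishing on $U$. In particular $\rho=N^{o(1)}$, and (iii) follows from Minkowski's theorems. By stability $\ell$ does not vanish on $U$, which gives (iv).
\end{proof}

\section{A Condition for Algebraic Independence}

A \emph{graded polyhedron} consists of a lattice $\Lambda$, a linear map $\ell:\Lambda\to\Z$, and a full-dimensional polyhedron $P\subseteq V=\Lambda\otimes\R$, subject to two requirements. First, $P$ is given by finitely many inequalities $\mu(x)\geq c$, with $\mu\in V^*\setminus\{0\}$ and $c\in\R$. Second, $\ell(x)\geq0$ and $\|x\|\ll1+\ell(x)$ on $P$. We write $G(P)$ for the group of rational linear automorphisms of $V$ that preserve $P$ and $\ell$.

A \emph{weight} is a function $p:\Lambda\to\Q$ that, for some integer $g\geq1$, agrees with a polynomial on each coset of $g\Lambda$. We extend $p$ by zero to $V$ and put
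\[
H(P,p;t):=\sum_{x\in P}p(x)\,t^{\ell(x)}.
\]
The coefficients of this power series grow at most polynomially.

\begin{example}\label{ex}
Let $P\subseteq\R^3$ be given by $n_1,n_2\geq0$ and $1\leq m\leq n_1\sqrt2+n_2\sqrt3$, with $\ell=n_1+n_2$. Then $H(P,1;t)=\sum\lfloor n_1\sqrt2+n_2\sqrt3\rfloor t^{n_1+n_2}$. The vector $v=(3,1,6)$ is almost parallel to the irrational facet. Along that facet, $\one_P(x)-\one_P(x-v)$ is supported in a slab of vertical width less than $0.026$. Along the other facets the slabs are thick, and further differences are needed to thin them out.

Irrational faces can also cancel each other. For irrational $\theta$, the cone $n\theta\leq m\leq n(\theta+1)$ has exactly $n$ lattice points at height $n\geq1$, so its series is rational. Its two edges are identified by the rational shear $(n,m)\mapsto(n,m+n)$.
\end{example}

The next definition excludes such cancellation for one face of each polyhedron. The \emph{direction} of a face is the linear subspace parallel to its affine hull. A face is \emph{stable} if its direction is stable and is spanned by the recession cone of the face. An \emph{equivalence} from a face $\Phi$ of $P$ to a face $\Phi'$ of $P'$ is a rational linear isomorphism $A:V\to V'$ with $\ell'A=\ell$ that maps the direction of $\Phi$ onto that of $\Phi'$.

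\begin{definition}
A family $\mathcal P$ of graded polyhedra is \emph{rigid} if each $P\in\mathcal P$ has a stable face $\Phi$, called its \emph{marked face}, with the following property. Whenever $A$ is an equivalence from $\Phi$ to a face $\Phi'$ of some $P'\in\mathcal P$, we have $P'=P$, $A\in G(P)$ and $A\Phi=\Phi'$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\mathcal P$ be a rigid family. For each $P\in\mathcal P$ let $\mathcal W(P)$ be a linearly independent set of $G(P)$-invariant weights. Then for every Pisot or Salem number $\beta$ the numbers
\[
H(P,p;1/\beta)\qquad(P\in\mathcal P,\ p\in\mathcal W(P))
\]
are algebraically independent.
\end{theorem}

\begin{proof}
Suppose that these numbers satisfy a non-trivial polynomial relation. After scaling, its coefficients are integers and the weights that occur are integer-valued. A monomial $\nu$ in the series $H(P,p;t)$ equals $H(P_\nu,p_\nu;t)$, where $P_\nu\subseteq V_\nu=\Lambda_\nu\otimes\R$ is the product of the polyhedra and $p_\nu$ is the tensor product of the weights. The constant monomial corresponds to a point. A product is graded by the sum of the gradings, and we denote all gradings by $\ell$. Thus
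\[
E(t):=\sum_\nu c_\nu H(P_\nu,p_\nu;t)\in\Z[[t]]\qquad\text{satisfies}\qquad E(1/\beta)=0,
\]
where $\nu$ runs over finitely many distinct monomials and all $c_\nu\neq0$. Put $f_\nu=p_\nu\one_{P_\nu}$.

Let $D$ be the largest of the dimensions of the $V_\nu$. Among the monomials of dimension $D$ choose one, $\nu_0$, with the fewest factors, say $k$. Write its polyhedron as $P_1\times\cdots\times P_k$, with repetitions allowed, in the space $V=V_1\oplus\cdots\oplus V_k$ with lattice $\Lambda=\Lambda_1\oplus\cdots\oplus\Lambda_k$. Let $\Phi_i$ be the marked face of $P_i$ and $U_i$ its direction, with associated $\kappa_i$ and $B_i(N)$. Fix $a=(a_1,\ldots,a_k)$ with $a_i\in\Phi_i$. We examine the $k$ faces at $k$ different scales, by setting
\[
\gamma_i:=\frac1{i+1},\qquad\Omega:=B_1(X^{\gamma_1})\times\cdots\times B_k(X^{\gamma_k}).
\]

Let $\mathcal M_\nu$ consist of the coordinate forms on $V_\nu$ and the forms in the inequalities defining $P_\nu$. Each of them depends on a single factor of $V_\nu$. A \emph{box} in $V_\nu$ is a set
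\[
B=\{y:|\mu(y)|\leq w_\mu\text{ for all }\mu\in\mathcal M_\nu\},\qquad0<w_\mu\leq X^2.
\]
It is \emph{$\varepsilon$-thin} if $\ell$ vanishes on $\Lambda_\nu\cap X^{-\varepsilon}B$. A rational isomorphism $A:V\to V_\nu$ is \emph{admissible} if it preserves $\ell$ and restricts on each $V_i$ to an isomorphism $A_i$ onto a factor of $V_\nu$, inside which $A_iU_i$ is the common kernel of some forms of $\mathcal M_\nu$. By Proposition~\ref{prop:stable}(i) there are finitely many admissible maps, and each $G(P_i)$ is finite. Finally, let $T^v$ be the shift $(T^vf)(x)=f(x-v)$.

Two claims are needed at this point; we prove them after the theorem.

\begin{claim}\label{cl:recurrence}
Fix $\varepsilon>0$ and $\nu$. For every large $X$ there is an operator $R_\nu$, a product of $O(1)$ factors $1-T^v$ with $v\in\Lambda_\nu$ and $\ell(v)>0$, with the following property. The set of $x$ with $R_\nu f_\nu(x)\neq0$ and $\ell(x)\leq X$ is a union of $O(1)$ sets $S$, and each difference set $S-S$ lies in an $\varepsilon$-thin box.
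\end{claim}

\begin{claim}\label{cl:matching}
There is $\varepsilon\in(0,1/4)$ such that the following holds for all large $X$, all $\nu$, and all $\varepsilon$-thin boxes $B\subseteq V_\nu$. If the first components of
\[
\Sigma:=\{(x,x')\in\Lambda\times\Lambda_\nu:\ x\in2X^\varepsilon\Omega,\ x'\in B,\ |\ell(x)-\ell(x')|\leq X^\varepsilon\}
\]
span $V$, then $\Sigma$ lies in the graph of an admissible map.
\end{claim}

\medskip\noindent\emph{Step 1: a local identity.}
Take $\varepsilon$ from Claim~\ref{cl:matching} and $R_\nu=\sum_qr_{\nu,q}T^q$ from Claim~\ref{cl:recurrence}. Put
\[
Q_\nu(t):=\sum_qr_{\nu,q}t^{\ell(q)},\qquad Q:=\prod_\nu Q_\nu,\qquad Q/Q_\nu=:\sum_\sigma b_{\nu,\sigma}t^\sigma.
\]
These sums have $O(1)$ terms and bounded coefficients, and all $\ell(q)$ and $\sigma$ are non-negative. The coefficients of $QE=\sum e_nt^n$ are
\begin{equation}\label{eq:en}
e_n=\sum_{\nu,\sigma}c_\nu b_{\nu,\sigma}\sum_{\substack{x'\in V_\nu\\ \ell(x')+\sigma=n}}R_\nu f_\nu(x').
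\end{equation}
They satisfy the hypotheses of Proposition~\ref{prop:gap} with $C$ independent of $X$.

Put $\lambda=\log^3X$ and $\mathcal R=\Lambda\cap(a+X^\varepsilon\Omega)$. For large $X$ we have $\ell(x)+\lambda\leq X$ on $\mathcal R$. Fix $\nu$, $\sigma$ and a set $S$ from Claim~\ref{cl:recurrence}, and consider the pairs
\[
(x,x')\in\mathcal R\times S\qquad\text{with}\qquad|\ell(x')+\sigma-\ell(x)|\leq\lambda.
\]
The difference of two such pairs lies in a set $\Sigma$ as in Claim~\ref{cl:matching}. So either all the points $x$ lie in an affine hyperplane, or all the pairs satisfy $x'=Ax+u$ for one admissible $A$ and one rational vector $u$ with bounded denominator.

Let $\mathcal T$ be the set of tuples $\tau=(\nu,\sigma,A,u)$ arising in the second case. Add to it all tuples $(\nu,\sigma,A,q)$ with $A:V\to V_\nu$ admissible, $r_{\nu,q}b_{\nu,\sigma}\neq0$ and $\ell(q)+\sigma\leq\lambda$. Then $|\mathcal T|=O(1)$, and $j_\tau:=\ell(u)+\sigma$ is an integer in $[-\lambda,\lambda]$ for each $\tau\in\mathcal T$.

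Call $x\in\mathcal R$ \emph{good} if it avoids the hyperplanes of the first case, and distinct tuples with the same $\nu$ and $\sigma$ give distinct points $Ax+u$. All $x\in\mathcal R$ outside $O(1)$ affine hyperplanes are good. For good $x$ and integers $|j|\leq\lambda$, equation~\eqref{eq:en} becomes
\[
e_{\ell(x)+j}=\sum_{\tau\in\mathcal T,\ j_\tau=j}c_\nu b_{\nu,\sigma}\,R_\nu f_\nu(Ax+u).
\]
Choose an integer $\lambda_1\in[\lambda/4,\lambda/2]$ at distance more than $\log^2X$ from every $|j_\tau|$. Apply Proposition~\ref{prop:gap} at $m=\ell(x)\pm\lambda_1$ and subtract. This gives
\[
\sum_{\tau\in\mathcal T,\ |j_\tau|\leq\lambda_1}c_\nu b_{\nu,\sigma}\,\beta^{-j_\tau}R_\nu f_\nu(Ax+u)=0.
\]
Expanding $R_\nu$ and collecting terms according to $y=u-q$, we obtain for all good $x$
\begin{equation}\label{eq:local}
\sum_{(\nu,A,y)}c_\nu\,\omega(\nu,A,y)\,f_\nu(Ax+y)=0.
\end{equation}
There are $O(1)$ terms, and the real numbers $\omega(\nu,A,y)$ do not depend on $x$. Each $y$ is rational with bounded denominator, and
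\begin{equation}\label{eq:ly}
\ell(y)=j_\tau-\sigma-\ell(q)\leq\lambda.
\end{equation}
Because of the tuples added to $\mathcal T$, every admissible $A:V\to V_\nu$ satisfies
\[
\omega(\nu,A,0)=\sum_{\sigma+\ell(q)\leq\lambda_1}b_{\nu,\sigma}r_{\nu,q}\,\beta^{-\sigma-\ell(q)}=:\omega_0.
\]
This is the value at $1/\beta$ of $Q$ truncated at degree $\lambda_1$, so it is independent of $\nu$ and $A$. It equals $Q(1/\beta)+O(\beta^{-\lambda_1})$. Since $Q$ is a product of $O(1)$ binomials $1-t^n$ with $n\geq1$, we have $Q(1/\beta)\gg1$. Hence $\omega_0\neq0$ for large $X$.

\medskip\noindent\emph{Step 2: rescaling.}
For a term of~\eqref{eq:local}, let $y_i$ be the component of $y$ in $A_iV_i$. Pass to a sequence $X\to\infty$ along which the terms are indexed by a fixed set. We may assume, for each term, that $\nu$ and $A$ are constant, that each $y_i$ is always zero or never zero, and that $\log(1+\|y_i\|)/\log X$ has a limit in $[0,\infty]$. Choose $\gamma_i'$ close to $\gamma_i$ and different from all these limits. Then choose $0<\delta<\min\gamma_i'$ so that every limit is at distance more than $\delta$ from every $\gamma_i'$. Finally choose $\eta>0$ with
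\[
\eta<\frac\delta2\min(1,\kappa_1,\ldots,\kappa_k)
\qquad\text{and}\qquad
X^{2\eta}\prod_iB_i(X^{\gamma_i'})\subseteq X^\varepsilon\Omega.
\]
Introduce coordinates $\xi_i\in U_i$ and $\zeta_i\in U_i^\perp$ by
\[
x_i=a_i+M_i\xi_i+m_i\zeta_i,\qquad M_i:=X^{\gamma_i'+\eta}\to\infty,\quad m_i:=X^{-\kappa_i\gamma_i'+\eta}\to0.
\]
Any bounded region in these coordinates eventually lies in $a+X^\varepsilon\Omega$. By Proposition~\ref{prop:stable}(iii), $\Lambda$ contains $D$ independent vectors whose lengths in these coordinates tend to zero.

The condition $Ax+y\in P_\nu$ is a list of inequalities $\mu(A_ix_i+y_i)\geq c$. If $\mu A_i$ does not vanish on $U_i$ we divide the inequality by $M_i$, and otherwise by $m_i$. It then reads, respectively,
\[
\mu(A_i\xi_i)+\frac{m_i}{M_i}\mu(A_i\zeta_i)+s\geq0
\qquad\text{or}\qquad
\mu(A_i\zeta_i)+s\geq0,
\]
where $s$ depends on $X$. We may assume that each $s$ tends to a limit $s_\infty\in[-\infty,\infty]$. Call an inequality \emph{tight} if it is of the second kind and $s_\infty=0$. Choose $\xi_i^0$ in the relative interior of the recession cone of $\Phi_i$, so that $\mu(A_i\xi_i^0)+s_\infty\neq0$ for all inequalities of the first kind. This is possible because that cone spans $U_i$.

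There is a fixed neighbourhood $\mathcal N$ of $(\xi^0,0)$ on which, for large $X$, each non-tight inequality holds everywhere or fails everywhere. Discard the terms for which one of them fails. For each remaining term let $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$, where
\[
\Gamma_i:=\{\zeta_i\in U_i^\perp:\ \mu(A_i\zeta_i)\geq0\text{ for each tight inequality in }x_i\}.
\]

Fix $g\geq1$ such that every function $x\mapsto p_\nu(Ax+y)$ is polynomial on the cosets of $g\Lambda$. Let $\zeta$ lie on none of the hyperplanes $\mu(A_i\zeta_i)=0$ of the tight inequalities, and scale it so that $(\xi^0,\zeta)\in\mathcal N$. For large $X$, on a small fixed ball around this point, the left side of~\eqref{eq:local} is the sum of $c_\nu\omega(\nu,A,y)p_\nu(Ax+y)$ over the remaining terms with $\zeta\in\Gamma$. On a given coset of $g\Lambda$ this sum is a polynomial of bounded degree. Multiplied by the equations of $O(1)$ hyperplanes, it vanishes at all points of the coset in the ball. These points include a $D$-dimensional grid with arbitrarily many points on each side, so the polynomial is zero. Only finitely many sign patterns of $\zeta$ occur. Hence for all large $X$ and \emph{every} $x\in\Lambda$,
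\begin{equation}\label{eq:cones}
\sum_{\text{remaining terms}}c_\nu\,\omega(\nu,A,y)\,p_\nu(Ax+y)\,\one_\Gamma(\zeta)=0\qquad\text{for almost all }\zeta.
\end{equation}

\medskip\noindent\emph{Step 3: the cones without lines.}
Call a term \emph{principal} if $y=0$ and, for each $i$, the factor of $P_\nu$ in $A_iV_i$ is a copy of $P_i$ and $A_i\in G(P_i)$. The inequalities of a principal term say that $x_i\in P_i$. Those of the first kind hold on $\mathcal N$ by the choice of $\xi^0$. Those of the second kind have $s=0$ if they are equalities on $\Phi_i$, and $s_\infty=+\infty$ otherwise. So principal terms are not discarded, and they all have the same cone $\Gamma^0$: the product of the tangent cones of the $P_i$ along the $\Phi_i$, intersected with the $U_i^\perp$. This cone has non-empty interior and contains no line.

Conversely, take a remaining term whose cone contains no line. We show that it is principal. Fix $i$, let $P'$ be the factor of $P_\nu$ in $A_iV_i$, and put
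\[
z:=A_i(a_i+M_i\xi_i^0)+y_i.
\]
As $\Gamma_i$ contains no line, the forms of the tight inequalities of $P'$ have common kernel $A_iU_i$. For these inequalities $\mu(z)-c=o(m_i)$, and for the others $\mu(z)-c\gg m_i$. The tight equations $\mu=c$ form a fixed linear system with arbitrarily good approximate solutions. It is therefore solvable, and has a solution $z'=z+o(m_i)$. The other inequalities are strict at $z'$. So $z'$ is in the relative interior of a face $\Phi'$ of $P'$ with direction $A_iU_i$. By rigidity $P'=P_i$, $A_i\in G(P_i)$ and $\Phi'=A_i\Phi_i$.

Since $a_i+M_i\xi_i^0\in\Phi_i$, the vector $A_i^{-1}y_i$ is within $o(m_i)$ of $U_i$. Suppose that $y_i\neq0$. If $\|y_i\|\leq X^{\gamma_i'-\delta}$, then a bounded multiple of $A_i^{-1}y_i$ is a non-zero point of $\Lambda_i$ in $X^{-\rho}B_i(X^{\gamma_i'-\delta/2})$, for a fixed $\rho>0$; here we use $\eta<\kappa_i\delta/2$. This contradicts Proposition~\ref{prop:stable}(iii). By the choice of $\delta$ we must have $\|y_i\|\geq X^{\gamma_i'+\delta}$. Then $z'=y_i+o(\|y_i\|)$, and $z'\in P'$ gives $\ell(y_i)\gg\|y_i\|$. Thus each $\ell(y_i)$ is non-negative, and exceeds $\lambda$ unless $y_i=0$. By~\eqref{eq:ly} we have $y=0$, and the term is principal.

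\medskip\noindent\emph{Step 4: conclusion.}
Cones containing lines can be removed by a familiar device (compare~\cite{Lawrence}). The cone of each non-principal term in~\eqref{eq:cones} is invariant under translation by some $w\neq0$. Applying the product of the operators $1-T^w$ in the variable $\zeta$ kills all these terms. It does not kill $\one_{\Gamma^0}$. Indeed, the Laplace transform of the result is
\[
\prod_w\bigl(1-e^{-\langle\psi,w\rangle}\bigr)\int_{\Gamma^0}e^{-\langle\psi,\zeta\rangle}\,d\zeta,
\]
which is finite and non-zero for generic $\psi$ in the interior of the dual cone. As $\omega_0\neq0$, the sum of $c_\nu p_\nu(Ax)$ over the principal terms is zero for all $x\in\Lambda$.

A principal term is specified by a monomial $\nu$, a bijection $\pi$ matching $P_1,\ldots,P_k$ with equal factors of $P_\nu$, and elements $A_i\in G(P_i)$. Every such choice gives an admissible map, and so occurs. Write $p_{\nu,j}$ for the weight on the $j$-th factor of $P_\nu$. Since the weights are invariant, dividing by $\prod_i|G(P_i)|$ leaves
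\[
\sum_\nu c_\nu\sum_\pi p_{\nu,\pi(1)}\otimes\cdots\otimes p_{\nu,\pi(k)}=0.
\]
The tensors $p_1\otimes\cdots\otimes p_k$ with $p_i\in\mathcal W(P_i)$ are linearly independent, and each determines the monomial it comes from. The coefficient of the tensor $p_{\nu_0}$ is a positive multiple of $c_{\nu_0}\neq0$. This is a contradiction.
\end{proof}

We now supply the two deferred proofs.

\begin{proof}[Proof of Claim~\ref{cl:recurrence}]
We drop the index $\nu$, so that $\Lambda$ here stands for $\Lambda_\nu$. If $y\in\Lambda$, $\|y\|\leq X$ and $\mu\in\mathcal M$, then by Liouville's inequality either $\mu(y)=0$ or $X^{-O(1)}\leq|\mu(y)|\ll X$. So we can divide the vectors $y\in\Lambda$ with $\|y\|\leq X$ and $\ell(y)>0$ into $O(1)$ classes, in such a way that
\begin{equation}\label{eq:class}
|\mu(y)|\geq X^{-\varepsilon/2}|\mu(y')|\qquad\text{for all }\mu\in\mathcal M
\end{equation}
whenever $y$ and $y'$ are in the same class. Choose one vector $v$ from each class. Let $p$ be polynomial of degree less than $n$ on the cosets of $g\Lambda$, and set
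\[
R:=\prod_v(1-T^{gv})^n.
\]

Suppose that $Rf(x)\neq0$ and $\ell(x)\leq X$. Then $x-q\in P$ for some shift $q$ occurring in $R$, so $\|x\|\ll X$. For each chosen $v$ there is a shift $q_v$, occurring in the product of the other factors, with $(1-T^{gv})^nf(x-q_v)\neq0$. Since $(1-T^{gv})^np=0$, the progression $x-q_v-jgv$, $0\leq j\leq n$, has a point inside $P$ and a point outside. So for some defining inequality $\mu_v\geq c_v$ of $P$,
\[
\mu_v(v)\neq0\qquad\text{and}\qquad|\mu_v(x-q_v)-c_v|\leq ng|\mu_v(v)|.
\]
Group the points $x$ according to the data $(q_v,\mu_v,c_v)_v$. This gives $O(1)$ sets $S$. Each $S-S$ lies in the box $B$ defined by $|\mu_v(y)|\leq2ng|\mu_v(v)|$ for all $v$, together with $|\mu(y)|\leq CX$ for all $\mu\in\mathcal M$ and a suitable constant $C$.

If $B$ were not $\varepsilon$-thin, there would be $y\in\Lambda\cap X^{-\varepsilon}B$ with $\ell(y)>0$. For large $X$ we have $\|y\|\leq X$, so $y$ is in the class of some chosen $v$. But then $|\mu_v(y)|\leq2ngX^{-\varepsilon}|\mu_v(v)|$ contradicts~\eqref{eq:class}.
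\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:matching}]
If the claim is false, there is a sequence of counterexamples with $\nu$ fixed, $\varepsilon\to0$ and $X\to\infty$. Write $V'=V_\nu$, with factors $V_1',\ldots,V_{k'}'$ and grading $\ell'$.

\emph{The box has small volume.} Take a reduced basis of $\Lambda_\nu$ for the norm whose unit ball is $B$. Call a basis vector \emph{long} if its norm exceeds $X^{-\varepsilon}$. The form $\ell'$ vanishes on the other basis vectors, and the long coordinates of a point of $B$ are $\ll X^\varepsilon$. Choose $D$ pairs in $\Sigma$ with independent first components. Suppose that the vectors of long coordinates of their second components are linearly dependent. Then they satisfy a relation with integer coefficients of size at most $X^{o(1)}$. The same combination of the first components is a non-zero $x\in\Lambda\cap X^{o(1)}\Omega$ with $|\ell(x)|\leq X^{o(1)}$. But if $i$ is least with $x_i\neq0$, Proposition~\ref{prop:stable}(iv) gives $|\ell(x)|=X^{\gamma_i+o(1)}$.

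So for large $X$ these $D$ vectors are independent. Hence $\dim V'=D$, the second components of $\Sigma$ span $V'$, and all basis vectors are long. In particular $\vol B\leq X^{o(1)}$. By the choice of $\nu_0$ we also have $k'\geq k$.

\emph{All factors have degree zero.} Apply Proposition~\ref{prop:degree} to the sets $\Sigma$. The resulting space $W\subseteq V\oplus V'$ projects onto both $V$ and $V'$. So we may regard $V^*$ and $V'^*$ as subspaces of $W^*$, whose sum is $W^*$.

For non-zero $\phi_i\in V_i^*$, put $h_0(\phi_i)=-\kappa_i\gamma_i$ if $\phi_i$ vanishes on $U_i$, and $h_0(\phi_i)=\gamma_i$ otherwise. Extend $h_0$ to $V^*$ by taking the maximum over the non-zero components. Then $h\leq h_0$. Every non-zero $\phi\in V^*$ belongs to a basis adapted to the filtration defined by $h_0$. On such a basis $h_0$ sums to zero, while $h$ has non-negative sum. Hence $h=h_0$ on $V^*$, and each $V_i^*$ has degree zero.

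Choose $\mu_1,\ldots,\mu_D\in\mathcal M_\nu$ maximising $|\det(\mu_j/w_{\mu_j})|$. We may assume that this choice is the same for all $X$. By Cramer's rule the parallelepiped $\{y:|\mu_j(y)|\leq w_{\mu_j}\text{ for all }j\}$ lies in $D\cdot B$. So $\prod_jw_{\mu_j}\ll\vol B$, and $\sum_jh(\mu_j)\leq0$. The $\mu_j$ are a union of bases of the spaces $V_1'^*,\ldots,V_{k'}'^*$. Since degrees are non-negative, each of these spaces has degree zero, and $h$ sums to zero on each of these bases.

\emph{Every rational subspace of $V^*$ of degree zero is a sum of some of the $V_i^*$.} By Proposition~\ref{prop:stable}(ii), the only such subspaces of $V_i^*$ are $0$ and $V_i^*$. Let $Y\subseteq V^*$ be minimal among the non-zero rational subspaces of degree zero, and put $Z_i=\bigoplus_{j\neq i}V_j^*$. The projection $Y\to V_i^*$ has kernel $Y\cap Z_i$ and image $(Y+Z_i)\cap V_i^*$. Both have degree zero, so the projection is zero or bijective. Suppose it is bijective, and take a basis of $Y$ on which $h$ sums to zero. Projection does not increase $h$, and $h$ has non-negative sum on the projected basis. So $h$ is preserved on this basis, and the maximum of $h$ on $Y$ is $\gamma_i$. The $\gamma_i$ are distinct, so exactly one projection is non-zero, and $Y=V_i^*$. A general non-zero $Y$ of degree zero thus contains some $V_i^*$. Then $Y=V_i^*\oplus(Y\cap Z_i)$, and the assertion follows by induction.

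\emph{The space $W$ is an admissible graph.} Let $L\subseteq W^*$ be spanned by $\ell-\ell'$. By the definition of $\Sigma$ we have $h(\ell-\ell')\leq0$, so $L$ has degree zero. The space $V^*\cap(V'^*+L)$ has degree zero and contains $\ell$, which has a non-zero component in every $V_i^*$. So this space is $V^*$. It follows that $V^*\cap V'^*$ has codimension at most one in $V^*$. It also has degree zero, and every $V_i^*$ has dimension at least two. Hence $V^*=V'^*=W^*$, and for the same reason $L=0$.

Thus $W$ is the graph of a rational isomorphism $A:V\to V'$ with $\ell'A=\ell$. Each $V_j'^*$ is a non-empty sum of spaces $V_i^*$. As $k'\geq k$, each is a single $V_i^*$, so $A$ maps factors to factors. Since $h$ sums to zero on the forms $\mu_j$ lying in $V_i^*$, exactly $\dim V_i-\dim U_i$ of them vanish on $U_i$. Their common kernel in $A_iV_i$ is $A_iU_i$. So $A$ is admissible, and its graph contains $\Sigma$. This contradicts the choice of the sequence.
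\end{proof}

\section{Hecke-Mahler Series in Higher Dimension}

We now check rigidity for the series of the introduction. Note that an equivalence carries a stable direction to a stable direction, and that a stable direction lies in no rational hyperplane.

\begin{theorem}\label{thm:slopes}
Let $\beta$ be a Pisot or Salem number. Let $\theta_1,\ldots,\theta_r$ be real algebraic numbers with $1,\theta_1,\ldots,\theta_r$ linearly independent over $\Q$, and let $\alpha,\alpha_1,\ldots,\alpha_r\in\R$. Then each of the following two families is algebraically independent:
\begin{align*}
&\sum_{n=0}^\infty n^j\lfloor n\theta_1+\alpha_1\rfloor^{k_1}\cdots\lfloor n\theta_r+\alpha_r\rfloor^{k_r}\,\beta^{-n}
&&\bigl(j\in\N,\ (k_1,\ldots,k_r)\in\N^r\setminus\{0\}\bigr);\\
&\sum_{n\in\N^r}\frac{n_1^{j_1}\cdots n_r^{j_r}\lfloor n_1\theta_1+\cdots+n_r\theta_r+\alpha\rfloor^{k}}{\beta^{n_1+\cdots+n_r}}
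&&\bigl((j_1,\ldots,j_r)\in\N^r,\ k\geq1\bigr).
\end{align*}
In particular, both numbers in~\eqref{eq:multi} are transcendental for every non-constant polynomial $f$ with algebraic coefficients.
\end{theorem}
\begin{proof}
Adding integers to the slopes and intercepts changes each family by an invertible rational linear map, up to adding elements of $\Q(\beta)$. So we may take all slopes and intercepts positive.

For non-empty $I\subseteq\{1,\ldots,r\}$, let $P_I\subseteq\R\times\R^I$ be given by $n\geq0$ and $1\leq m_i\leq n\theta_i+\alpha_i$ for $i\in I$, with $\ell=n$. Mark the unbounded edge on which $m_i=n\theta_i+\alpha_i$ for all $i\in I$. Its direction is spanned by $(1,(\theta_i)_{i\in I})$ and is stable. Every other edge is parallel to a rational hyperplane. An equivalence between the marked edges of $P_I$ and $P_J$ maps $(1,(\theta_i)_{i\in I})$ to $(1,(\theta_j)_{j\in J})$. Linear independence forces $I=J$, and the equivalence is the identity by Proposition~\ref{prop:stable}(i). So the family $(P_I)$ is rigid and each $G(P_I)$ is trivial. Apply Theorem~\ref{thm:main} to the linearly independent weights $n^j\prod_{i\in I}(m_i^{k_i}-(m_i-1)^{k_i})$, with all $k_i\geq1$. The sums over the $m_i$ telescope and give the first family.

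For the second family let $P\subseteq\R^r\times\R$ be given by $n_i\geq0$ and $1\leq m\leq\sum n_i\theta_i+\alpha$, with $\ell=\sum n_i$. One facet is stable and the others are rational. By Proposition~\ref{prop:stable}(i), $\{P\}$ is rigid and $G(P)$ is trivial. Use the weights $n_1^{j_1}\cdots n_r^{j_r}(m^k-(m-1)^k)$.
\end{proof}

For a point $v\in\R^r$, let $\langle v\rangle$ be the $\Q$-linear span of the numbers $1,v_1,\ldots,v_r$.

\begin{theorem}\label{thm:ehrhart}
Let $r\geq1$ and let $\Pi\subseteq\R^r$ be a full-dimensional convex polytope with algebraic vertices. Suppose that some vertex $v$ has $\dim\langle v\rangle=r+1$, and that $\langle v'\rangle\neq\langle v\rangle$ for every other vertex $v'$. Then for every Pisot or Salem number $\beta$, the Ehrhart series
\[
\sum_{n=0}^\infty\#(n\Pi\cap\Z^r)\,t^n
\]
and all its derivatives take algebraically independent values at $t=1/\beta$.
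\end{theorem}
\begin{proof}
Let $P$ be the cone over $\{1\}\times\Pi$, graded by the first coordinate $n$. The edge through $(1,v)$ is stable. An equivalence to the edge through $(1,v')$ maps $(1,v)$ to $(1,v')$, so $\langle v'\rangle=\langle v\rangle$ and $v'=v$. It is then the identity, by Proposition~\ref{prop:stable}(i). Apply Theorem~\ref{thm:main} to the weights $n(n-1)\cdots(n-j+1)$ for $j\geq0$.
\end{proof}

The interval $[\theta,\theta+1]$ from Example~\ref{ex} shows that the condition on the other vertices cannot be dropped.

Finally, let $K\neq\Q$ be a totally real field. A \emph{weight on $K$} is a weight on some full lattice $\Lambda\subseteq K$ with $\Tr\Lambda\subseteq\Z$, extended by zero to $K$. These functions form a $\Q$-vector space. Put
\[
\Theta_K(p):=\sum_{x\in K,\;x\succ0}p(x)\,\beta^{-\Tr x}.
\]
The number~\eqref{eq:hecke} is $\Theta_K(\one_{\mathcal O_K})$.

These sums also cover Hecke's series in several variables. Let $M\subseteq K$ be a lattice with basis $b_1,\ldots,b_d$, and consider $\sum z_1^{n_1}\cdots z_d^{n_d}$, taken over $x=\sum n_jb_j\succ0$. Suppose that it converges at a point where each $z_j$ is a root of unity times an integer power of $\beta$. Then the general term is $\chi(x)\beta^{-\Tr(\gamma x)}$, with $\gamma\succ0$ in $K$ and $\chi$ a character of $M$ of finite order. Substituting $x/\gamma$ for $x$ writes the value as a linear combination of numbers $\Theta_K(p)$ with algebraic coefficients.

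The map $\Theta_K$ is linear, and its value does not change when $p$ is averaged over $\Aut K$. Our principal application says that every algebraic relation among the numbers $\Theta_K(p)$ follows from these two facts.

\begin{theorem}\label{thm:hecke}
Let $\beta$ be a Pisot or Salem number. Let $K$ range over pairwise non-isomorphic totally real number fields of degree at least two. For each $K$ let $\mathcal W(K)$ be a linearly independent set of $\Aut K$-invariant weights on $K$. Then the numbers $\Theta_K(p)$, for all $K$ and all $p\in\mathcal W(K)$, are algebraically independent. In particular, the numbers
\[
\sum_{x\in\mathcal O_K,\;x\succ0}(\Tr x)^j\,(\mathrm N x)^k\,\beta^{-\Tr x}\qquad(j,k\in\N),
\]
where $\mathrm N$ is the norm, are algebraically independent as $K$, $j$ and $k$ vary.
\end{theorem}
\begin{proof}
We may assume that finitely many fields and weights are involved. For each $K$ choose one lattice with integral traces that carries all the weights in $\mathcal W(K)$. Let $P_K\subseteq K\otimes\R$ be the cone on which all real embeddings are non-negative, graded by the trace. Then $H(P_K,p;1/\beta)=p(0)+\Theta_K(p)$. Mark the facet on which a chosen embedding $\sigma$ vanishes. Its direction contains no non-zero element of $K$, so it is stable.

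Let $A:K\to K'$ be an equivalence from this facet to the facet of $P_{K'}$ on which an embedding $\sigma'$ vanishes. Then $\sigma'A$ is a scalar multiple of $\sigma$. Put $\iota(x)=A(x)/A(1)$. We have $\sigma'\iota=\sigma$, so $\iota$ is an isomorphism of fields, and $K'=K$. As $A$ preserves the trace, $\Tr\bigl((A(1)-1)\iota(x)\bigr)=0$ for all $x\in K$. Hence $A(1)=1$ and $A=\iota\in\Aut K$.

Automorphisms preserve $P_K$, and a facet of $P_K$ is determined by its direction. So the family $(P_K)$ is rigid, with $G(P_K)=\Aut K$, and Theorem~\ref{thm:main} applies. For the last assertion, note that trace and norm are invariant under $\Aut K$ and are algebraically independent polynomials when $K\neq\Q$.
\end{proof}

\end{document}
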